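\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\colim}{colim}

\title[Quotient algebras as Thom spectra]{Quotient algebras as Thom spectra and the topological Hochschild homology of Morava $K$-theory}
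\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Basu, Sagave and Schlichtkrull realize certain quotients of an even commutative ring spectrum as the modules underlying Thom spectra of loop maps. We determine the positive degrees for which such a theorem holds, and we show that for regular quotients in these degrees every algebra structure is obtained. We then prove, at all primes and heights, that the topological Hochschild cohomology of every Morava $K$-theory algebra is finite and free over Lubin--Tate theory. For $K(n)$ the rank is $(p-1)(p^2-1)\cdots(p^n-1)$, and we compute $\pi_*\THH(K(n))$.
\end{abstract}
\maketitle

\section{Introduction}
Let $R$ be a commutative ring spectrum which is even, meaning that its odd homotopy groups vanish. A sequence of homotopy classes determines an $R$-module
\[
R/(u_1,\dots,u_n)=R/u_1\wedge_R\dots\wedge_R R/u_n .
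\]
For classes of even degree this module admits an associative $R$-algebra structure, by Angeltveit \cite{Ang} for regular sequences and by Hahn and Wilson \cite{HW} in general. There are usually many such structures, and both the topological Hochschild homology $\THH^R$ and the topological Hochschild cohomology $\THH_R$ depend on the choice.

Basu, Sagave and Schlichtkrull approach these algebras through Thom spectra. For $u_i\in\pi_{2i}(R)$ they construct a loop map $f\colon SU(n+1)\to B\GL_1R$ whose Thom spectrum $T(f)$ is equivalent to $R/(u_1,\dots,u_n)$ as an $R$-module \cite[Theorem~1.4]{BSS}. They also express $\THH^R(T(f))$ as a Thom spectrum over a free loop space \cite[Theorem~1.7]{BSS}. In this paper we strengthen the first theorem to a statement about algebras, and we evaluate the second for every algebra structure on Morava $K$-theory.

\subsection{Quotient algebras as Thom spectra}
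We assign to the groups $S^1$, $SU(m+1)$ and $Sp(m)$ the \emph{types}
\[
(0),\qquad (2,4,\dots,2m),\qquad (2,6,\dots,4m-2).
\]
The type of a finite product of these groups is the concatenation of the types of the factors, in any order. If $G$ has type $(d_1,\dots,d_n)$, then $H_*(G;\bZ)$ is exterior on classes of degrees $d_i+1$.

\begin{theorem}\label{thm:thom}
Let $R$ be even, let $G$ be a product as above of type $(d_1,\dots,d_n)$, and let $u_i\in\pi_{d_i}(R)$. Suppose that $1+u_i$ is a unit whenever $d_i=0$.
\begin{enumerate}[(i)]
\item There is a loop map $f\colon G\to B\GL_1R$ with $T(f)\simeq R/(u_1,\dots,u_n)$ as $R$-modules.
\item Suppose that the sequence is regular, and let $A$ be any $R$-algebra whose unit induces an isomorphism $R_*/(u_1,\dots,u_n)\cong A_*$. Then $f$ can be chosen so that $T(f)\simeq A$ as $R$-algebras.
\end{enumerate}
In both cases $f$ represents $1+u_i$ on the circle factor belonging to an index with $d_i=0$. Conversely, if a list of positive even integers is not a type, then the quotient of $H\bZ$ by the zero classes in these degrees is not the Thom spectrum of any loop map to $B\GL_1H\bZ$.
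\end{theorem}

The theorem of \cite{BSS} is part (i) for $G=SU(n+1)$. The case of (ii) in which $R$ is a Lubin--Tate spectrum, $G$ is a torus and $A_*$ is the graded residue field goes back to Hopkins and Lurie \cite[\S3]{HL}. The converse is an application of the solution of the Steenrod problem by Andersen and Grodal \cite{AG}.

\subsection{Topological Hochschild homology of quotient algebras}
Let $\bT=(S^1)^r$. The $i$th circle gives a class $\beta_i\in\pi_2(\Sigma^\infty_+B\bT)$. Through the multiplication of $B\bT$, this class acts on the cohomology of $B\bT$ with coefficients in any spectrum, lowering degrees by two. A based map $w\colon B\bT\to B^2\GL_1R$ is a class in $(\gl_1R)^2(B\bT)$, so it determines units
\begin{equation}\label{eq:phi}
\phi_i=\beta_i\cdot w\in(\gl_1R)^0(B\bT)=R^0(B\bT)^\times .
\end{equation}
The constant term $\phi_i(0)$ is the unit represented by $\Omega w$ on the $i$th circle.

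\begin{theorem}\label{thm:thh}
Let $R$ be even and suppose that the classes $\phi_i(0)-1$ form a regular sequence in $R_*$. Put $A=T(\Omega w)$ and $J=(\phi_1-1,\dots,\phi_r-1)$. Then
\[
\pi_*\THH_R(A)\cong R^{-*}(B\bT)/J,\qquad
\pi_*\THH^R(A)\cong R_*(B\bT)/J\cdot R_*(B\bT)
\]
as $R_*$-algebras and as $R_*$-modules, respectively.
\end{theorem}

Angeltveit \cite{Ang} showed that $\pi_*\THH_R(A)$ has a presentation of this shape, with relations depending on the $A_\infty$ structure. Basu \cite{Bas} obtained the homological formula for the circle and $p$-adic $K$-theory. What matters for us is that all the relations are derived from the single class $w$.

\subsection{Morava $K$-theory}
Let $E$ be the Lubin--Tate spectrum of a formal group of height $n\geq1$ over a perfect field $k$ of characteristic $p$. Let $\fm$ be the maximal ideal of $E_0$, and write $E_*/\fm^\infty$ for the local cohomology module $H^n_\fm(E_*)$. For the Honda formal group over $\bF_{p^n}$ we denote this spectrum by $E_n$.

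\begin{theorem}\label{thm:finite}
Let $K$ be any $E$-algebra whose unit induces $E_*/\fm\cong K_*$. There is an integer $\mu$ with $1\leq\mu<p^{(n+1)^n-1}$ such that $\pi_*\THH_E(K)$ is a free $E_*$-module of rank $\mu$ and
\[
\pi_*\THH^E(K)\cong(E_*/\fm^\infty)^{\oplus\mu}.
\]
For $E=E_n$, the values of $\mu$ that occur include all products $m_1\cdots m_n$ in which $1\leq m_i\leq p^i-1$ and, for each $i$, either $m_i=p^i-1$ or $p\nmid m_i+1$.
\end{theorem}

At height one the bound is $\mu\leq p-1$, which is due to Angeltveit \cite{Ang}; see also \cite{Bas}. At higher heights Angeltveit proved that $\mu=1$ for sufficiently noncommutative multiplications, and \cite[Example~1.8]{BSS} reports structures realizing any $\mu$ with $p\geq(n+1)(\mu+1)+1$. For odd $p$ the theorem realizes every $\mu<p^n$ with $p\nmid\mu+1$. Its main content, however, is that $\mu$ is always finite. We do not claim that the upper bound is sharp or that the list of values is complete.

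Now let $\hE$ be the $K(n)$-localized Johnson--Wilson spectrum, so that
\[
\hE_*=\bZ_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}]^\wedge_{I_n},\qquad I_n=(p,v_1,\dots,v_{n-1}).
\]
Let $\mathcal A$ be the set of integer tuples $a=(a_0,\dots,a_{n-1})$ with $0\leq a_j\leq p^{n-j}-2$. It has $\prod_{i=1}^n(p^i-1)$ elements. Put $\|a\|=\sum_j a_jp^j$ and $\delta=\sum_{j=0}^{n-1}(2p^j-2)$.

\begin{theorem}\label{thm:Kn}
For every prime $p$, every $n\geq1$, and every $\hE$-algebra structure on $K(n)=\hE/I_n$, there are isomorphisms of $\hE_*$-modules
\[
\pi_*\THH_{\hE}(K(n))\cong\bigoplus_{a\in\mathcal A}\Sigma^{-2\|a\|}\hE_*,\qquad
\pi_*\THH^{\hE}(K(n))\cong\bigoplus_{a\in\mathcal A}\Sigma^{2\|a\|+\delta}\,\hE_*/I_n^\infty .
\]
\end{theorem}

By \cite[\S6]{Ang}, neither spectrum changes when the ground ring $\hE$ is replaced by the sphere spectrum. So the theorem also computes the absolute topological Hochschild homology and cohomology of these algebras. The problem goes back to \cite[\S5]{Ang}, where we believe finiteness for $K(n)$ was first predicted. We know of no earlier solution at general height.

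The idea behind the last two theorems is that $\sum_i\log(\phi_i)\,d\log_F(x_i)$ behaves like a closed one-form, whose image under the Cartier operator is prescribed by a power operation. This prevents it from vanishing modulo $\fm$ along a curve. The precise statements are Propositions~\ref{prop:cartier} and~\ref{prop:curve}. Two earlier uses of power operations in this setting are the remark on $p$-fold Massey products in \cite[\S3]{Ang} and the use of Rezk's logarithm at height one in \cite{Bas}.

\subsection{Notation and conventions}
We work in $\infty$-categories. Commutative ring spectra are $E_\infty$ rings and algebras are $E_1$ algebras. A map $f\colon X\to B\GL_1R$ is a local system of $R$-modules, and $T(f)$ is its colimit \cite{ABGHR}. We write $R_*=\pi_*(R)$, and $\Mod_A$ denotes right $A$-modules.

\subsection{Organization}
Theorem~\ref{thm:thom} is proved in Section~\ref{sec:thom} and Theorem~\ref{thm:thh} in Section~\ref{sec:thh}. In Section~\ref{sec:power} we derive the constraints that power operations impose on the units $\phi_i$. Section~\ref{sec:morava} contains the proofs of Theorems~\ref{thm:finite} and~\ref{thm:Kn}.

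\section{Quotient algebras as Thom spectra associated to Lie groups}\label{sec:thom}
In this section $R$ is even. We follow the obstruction argument of \cite[\S5]{BSS}, but we run it in a space that also records an algebra map to $A$.

\subsection{Algebra maps out of Thom spectra}\label{subsec:YA}
The space $B^2\GL_1R$ is the universal cover of the space of presentable $R$-linear categories equivalent to $\Mod_R$. A based map $w\colon B\to B^2\GL_1R$ from a connected space thus gives a local system $\{\cC_b\}$ of such categories. By \cite[\S7]{CCRY} there is an equivalence
\begin{equation}\label{eq:colim}
\colim_{b\in B}\cC_b\simeq\Mod_{T(\Omega w)},
\end{equation}
under which the structure functor at the base point is extension of scalars.

For an $R$-algebra $A$, consider the space of pairs consisting of a point $\cC$ of $B^2\GL_1R$ and a colimit preserving $R$-linear functor $\cC\to\Mod_A$. Let $Y_A$ be the component of the extension of scalars functor. There is a fiber sequence
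\begin{equation}\label{eq:YA}
\Omega Y_A\to B\GL_1R\to B\GL_1A\to Y_A\to B^2\GL_1R
\end{equation}
whose second map is induced by the unit of $A$. By \eqref{eq:colim}, a based lift of $w$ to $Y_A$ gives a functor $\Mod_{T(\Omega w)}\to\Mod_A$ under $\Mod_R$, and hence an algebra map $T(\Omega w)\to A$ \cite[\S4.8.5]{HA}. This is a form of the universal property of Antol\'in-Camarena and Barthel \cite{AB}.

If $R_*\to A_*$ is surjective, then the long exact sequence of \eqref{eq:YA} shows that $\pi_j(Y_A)=0$ for odd $j\geq3$.

\subsection{Generating complexes}
Let $G$ and the $u_i$ be as in Theorem~\ref{thm:thom}. We use the following classical facts, for which see \cite[Chapter~IV]{SE} and \cite{Bor}. There is a based complex $Q\subset G$ with one cell of dimension $d_i+1$ for each $i$. It is a wedge of circles, suspended complex projective spaces and quaternionic quasi-projective spaces, one for each factor of $G$. The Pontryagin ring $H_*(G;\bZ)$ is exterior on the classes of these cells. The ring $H^*(BG;\bZ)$ is polynomial on even generators and surjects onto $H^*(\Sigma Q;\bZ)$. Consequently
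\begin{equation}\label{eq:odd}
H^{\mathrm{odd}}(BG,\Sigma Q;\pi)=0\quad\text{for every abelian group }\pi.
\end{equation}
Let $Q_i$ be the $(d_i+1)$-skeleton of the wedge summand containing the $i$th cell.

\begin{lemma}\label{lem:g}
There is a based map $g\colon Q\to B\GL_1R$ such that, for each $i$, the top cell of the $R$-module $T(g|Q_i)$ is attached along the image of $u_i$ under the inclusion of the bottom cell $R$.
\end{lemma}
\begin{proof}
On a circle we take the map representing $1+u_i$. On the other summands we proceed one cell at a time. Let $Q'$ be $Q_i$ without its top cell, and suppose $g$ is defined on $Q'$. It extends over $Q_i$ because $\pi_{d_i}(B\GL_1R)=0$. The cofiber of $R\to T(g|Q')$ has homotopy in odd degrees only, so the resulting attaching class comes from some $u_i'\in\pi_{d_i}(R)$.

We may alter the extension by any $y\in\pi_{d_i+1}(B\GL_1R)=\pi_{d_i}(R)$, using the coaction $Q_i\to Q_i\vee S^{d_i+1}$. The Thom spectrum of $y$ is the cofiber of $\pm y$, by the description of Thom spectra over suspensions in \cite[\S4]{BSS}. So the alteration adds $\pm y$ to the attaching class, and we take $\pm y=u_i-u_i'$.
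\end{proof}

\begin{lemma}\label{lem:module}
If $f\colon G\to B\GL_1R$ is a loop map extending $g$, then $T(f)$ is equivalent to $R/(u_1,\dots,u_n)$ as an $R$-module under $R$.
\end{lemma}
\begin{proof}
Write $G=\bT\times G'$ with $G'$ simply connected, and choose a CW model of $G'$ with zero cellular differential. The multiplication $m\colon\prod_iQ_i\to G$ is the product of the identity of $\bT$ and a map of simply connected complexes, which we take to be cellular. Lemma~\ref{lem:g} provides maps $R/u_i\to T(g|Q_i)$ under $R$ that are equivalences on the top cells. Since $f$ is multiplicative, we obtain
\[
R/(u_1,\dots,u_n)\to T(g|Q_1)\wedge_R\dots\wedge_RT(g|Q_n)\simeq T(f\circ m)\to T(f).
\]
These maps respect the filtrations by dimension of cells, whose quotients are free $R$-modules. On the quotients, the generator indexed by a subset of $\{1,\dots,n\}$ goes to a unit multiple of the image under $m$ of the corresponding product of top cells. These images form a basis of the cellular chains of $G$, because they are the monomial basis of $H_*(G;\bZ)$. The composite is therefore an equivalence.
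\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thom}]
The odd homotopy groups of $B^2\GL_1R$ vanish. By \eqref{eq:odd}, the adjoint $\Sigma Q\to B^2\GL_1R$ of $g$ extends to a map $w$ on $BG$. Lemma~\ref{lem:module} with $f=\Omega w$ gives (i).

In (ii) each $u_i$ vanishes in $A_*$, so the unit of $A$ extends to a module map $T(g)\to A$. This is a map from the local system $g$ to the constant system $A$. Its $A$-linear extension is an equivalence at the base point, and hence everywhere. It thus provides a based null-homotopy of $Q\to B\GL_1A$. By \eqref{eq:YA}, the adjoint of $g$ lifts to $\Sigma Q\to Y_A$. This lift extends over $BG$, by \eqref{eq:odd} and obstruction theory in the universal cover of $Y_A$. We obtain a loop map $f$ extending $g$, together with an algebra map $T(f)\to A$. By Lemma~\ref{lem:module} and regularity, the units identify the homotopy of both sides with $R_*/(u_1,\dots,u_n)$. So the map is an equivalence.

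For the converse, suppose that the quotient of $H\bZ$ in positive even degrees $d_1,\dots,d_n$ is the Thom spectrum of a loop map on $X$. Its homotopy is the homology of $X$ with twisted integer coefficients. Each component of $X$ contributes $\bZ$ or $\bZ/2$ to $\pi_0=\bZ$, so $X$ is connected and the twist is trivial. Hence $H_*(X;\bZ)$ is free with Poincar\'e polynomial $\prod_i(1+t^{d_i+1})$. By the theorems of Hopf and Borel \cite{Bor}, $H^*(X;\bZ)$ is exterior and $H^*(BX;\bZ)$ is polynomial on generators of degrees $d_i+2$. By \cite[Theorem~1.1]{AG}, a finitely generated polynomial ring that is the integral cohomology of a space is a tensor product of cohomology rings of spaces $\CP^\infty$, $BSU(m)$ and $BSp(m)$. Thus $(d_1,\dots,d_n)$ is a type.
\end{proof}

\begin{remark}
Without regularity, an algebra structure on the quotient need not come from $G$. For $R=H\bZ$ and $G=SU(3)$ the only Thom algebra is $H\bZ\wedge SU(3)_+$, while the same module also carries the trivial square-zero multiplication.
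\end{remark}

\section{Topological Hochschild homology of Thom spectra over tori}\label{sec:thh}
We keep the notation of Theorem~\ref{thm:thh} and put $u_i=\phi_i(0)-1$. Then $A_*=R_*/(u_1,\dots,u_r)$ by Lemma~\ref{lem:module}. Let $\rho_i\colon S^2\times B\bT\to B\bT$ be multiplication with the bottom cell of the $i$th factor. For a cohomology class $y$ of $B\bT$, the class $\beta_i\cdot y$ is the double desuspension of $\rho_i^*y-\mathrm{pr}^*y$.

\begin{proof}[Proof of Theorem~\ref{thm:thh}]
We begin with cohomology. Let $\iota_b\colon\cC_b\to\Mod_A$ be the structure functors of \eqref{eq:colim}, and let $A_b$ be the endomorphism algebra of $\iota_b$. The $A_b$ form a local system of $R$-algebras with fiber $A$. Since $\THH_R(A)$ is the endomorphism algebra of the identity functor of $\Mod_A$, the universal property of the colimit gives
\begin{equation}\label{eq:lim}
\THH_R(A)\simeq\lim_{b\in B\bT}A_b .
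\end{equation}
The units $R\to A_b$ induce a ring map $\kappa\colon R^{-*}(B\bT)\to\pi_*\THH_R(A)$. The skeletal spectral sequences of both sides are concentrated in even degrees. So both sides are complete for the skeletal filtration, and the associated graded of $\kappa$ is the reduction $H^*(B\bT;R_*)\to H^*(B\bT;A_*)$. In particular $\kappa$ is surjective.

The functors $\iota_b$ define a lift $\tilde w\colon B\bT\to Y_A$ of $w$. Consider the fibration
\[
\Map(B\bT,Y_A)\to\Map(B\bT,B^2\GL_1R),
\]
based at $\tilde w$. Its connecting homomorphism from $\pi_2$ of the base to $\pi_1$ of the fiber sends a family of automorphisms of the identity functors of the $\cC_b$ to the induced automorphisms of the $\iota_b$. Up to inversion, it is therefore the map on units induced by $\kappa$. The unit $\phi_i$ is represented by $w\circ\rho_i$, which lifts to $\tilde w\circ\rho_i$. Hence $\kappa(\phi_i)=1$. The initial terms $u_i$ of the elements $\phi_i-1$ generate the kernel of the associated graded of $\kappa$. By completeness, $\ker\kappa=J$.

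For homology we use \cite[Theorem~1.7]{BSS}, which is proved in the present setting in \cite[\S7]{CCRY}. It identifies $\THH^R(A)$ with the Thom spectrum of
\[
LB\bT\xrightarrow{Lw}LB^2\GL_1R\simeq B\GL_1R\times B^2\GL_1R\xrightarrow{\mathrm{id}+\eta}B\GL_1R .
\]
The summand involving $\eta$ factors through a map $B\bT\to B\GL_1R$. Such a map is null, since $B\bT$ has even cells and $B\GL_1R$ has only odd homotopy. Identify $LB\bT$ with $\bT\times B\bT$ by multiplying based loops with constant loops. The other summand is trivial on $\{1\}\times B\bT$, and by the definition of $\beta_i\cdot w$ its monodromy around the $i$th circle is $\phi_i^{\pm1}$. Taking the colimit over $B\bT$ first, we get a spectral sequence
\[
H_*(\bT;R_*(B\bT))\Longrightarrow\pi_*\THH^R(A).
\]
Its $E^2$-term is the Koszul homology of the elements $\phi_i-1$ acting on $R_*(B\bT)$ by cap product. The skeletal filtration of $R_*(B\bT)$ is exhaustive, and its quotients are free $R_*$-modules on which $\phi_i-1$ acts as $u_i$. By regularity the higher Koszul homology vanishes, which gives the formula.
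\end{proof}

\begin{remark}\label{rem:circle}
Let $A_j$ be the Thom algebra of the $j$th circle. The argument for \eqref{eq:lim}, applied to the functor $\Mod_{A_j}\to\Mod_A$, identifies $\THH_R(A_j;A)$ with the limit of the $A_b$ over the $j$th factor $\CP^\infty$ of $B\bT$. It follows that the restriction $\pi_*\THH_R(A)\to\pi_*\THH_R(A_j;A)$ is surjective, and that it annihilates the Euler classes of the other factors.
\end{remark}

\section{Power operations and the units \texorpdfstring{$\phi_i$}{phi}}\label{sec:power}
In this section $E$ is a Lubin--Tate spectrum of height $n$. Choose a coordinate $x\in\tilde E^0(\CP^\infty)$, with formal group law $F$ and restriction $\epsilon\in\tilde E^0(S^2)$. Let $h_j$ be the coefficient of $x^{p^j}$ in the $p$-series $[p](x)$. Then $h_0=p,h_1,\dots,h_{n-1}$ is a regular system of parameters for $E_0$, the element $h_n$ is a unit, and $[p](x)$ has leading term $h_{j+1}x^{p^{j+1}}$ modulo $(h_0,\dots,h_j)$ for $j<n$.

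\subsection{The operation \texorpdfstring{$\theta$}{theta}}
Let $L$ be the $(2p-2)$-skeleton of $BC_p$ in the standard cell structure, and let $s\in E^0(L)$ be the Euler class of the standard character. If $X$ is a finite product of complex projective spaces, possibly of infinite dimension, then $E^0(X\times L)=E^0(X)[s]/(ps,s^p)$. Let $P\colon E^0(X)\to E^0(X\times L)$ be the restriction of the total $p$th power operation. Its values are invariant under the automorphisms of $C_p$, which multiply $s$ by the elements of $\bF_p^\times$ to first order. So the lowest nonconstant term of $P(f)$ has degree divisible by $p-1$, and
\[
P(f)=f^p+\theta(f)s^{p-1}
\]
for a natural operation $\theta\colon E^0(X)\to E^0(X)/p$. Calculations of the following kind are well known; compare \cite{Str} for $p=2$.

\begin{lemma}\label{lem:theta}
We have $\theta(1)=0$ and
\[
\theta(fg)=f^p\theta(g)+g^p\theta(f),\qquad
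\theta(f+g)=\theta(f)+\theta(g)+h_1\frac{(f+g)^p-f^p-g^p}{p}.
\]
For $0\leq j<n$, the element $\theta(h_j)$ is a unit multiple of $h_{j+1}$ modulo $(h_0,\dots,h_j)$.
\end{lemma}
\begin{proof}
The operation $P$ is multiplicative. Its deviation from additivity is the displayed integral polynomial times the transfer of $1$ \cite[Chapter~VIII]{BMMS}. That transfer is $[p](s)/s$ \cite[\S4]{Qui}, which equals $p+h_1s^{p-1}$ on $L$. This proves the formulas. They give $\theta(m)=h_1(m^p-m)/p$ for positive integers $m$, so $\theta(p)=-h_1$.

The external power of $\epsilon$ is a Thom class for the regular complex representation of $C_p$. So $P(\epsilon)$ is a unit multiple of $\epsilon\prod_{m=1}^{p-1}[m](s)$. Hence the power series $\theta(x)$ has zero constant term and invertible linear coefficient.

Now let $j\geq1$, write $[p](x)=\sum c_mx^m$, and reduce the values of $\theta$ modulo $(h_0,\dots,h_j)$. Then $\theta$ is additive, and the product rule gives
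\[
\theta([p](x))\equiv\sum_m\theta(c_m)x^{pm}+[p]'(x)^p\,\theta(x)\equiv\sum_m\theta(c_m)x^{pm},
\]
since $p$ divides $[p]'(x)$. By naturality, the left side is obtained by substituting $[p](x)$ in the series $\theta(x)$. Comparing the coefficients of $x^{p^{j+1}}$ finishes the proof.
\end{proof}

\subsection{A differential equation for the units}
Fix $w\colon B\bT\to B^2\GL_1E$ and put $\cO=E^0(B\bT)=E_0[[x_1,\dots,x_r]]$. The formula $\rho_i^*f=f+\epsilon D_if$ defines commuting derivations
\[
D_i=\frac{\partial F}{\partial y}(x_i,0)\,\frac{\partial}{\partial x_i}
\]
of $\cO$, the invariant derivations of $F(x,y)$. We put $H_{il}=D_l(\phi_i)/\phi_i$.

\begin{proposition}\label{prop:cartier}
We have $H_{il}=H_{li}$. There is an integer $c$, depending only on $p$, such that for all $i$
\[
\theta(\phi_i)\equiv c\,\phi_i^p\,D_i^{p-2}(H_{ii})\pmod p .
\]
\end{proposition}
\begin{proof}
For $m\geq1$ we identify $(\gl_1E)^{-2m}(B\bT)$ with $\cO$, letting $f$ correspond to the unit $1+\epsilon^{\wedge m}f$ on $S^{2m}\times B\bT$. For a unit $\phi$ we have $\rho_l^*(\phi)/\phi=1+\epsilon D_l(\phi)/\phi$. So $\beta_l$ acts as $\phi\mapsto D_l(\phi)/\phi$ in degree zero. The same computation shows that it acts as $D_l$ in degrees $-2m<0$. Therefore
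\begin{equation}\label{eq:beta}
H_{il}=\beta_l\beta_i\cdot w,\qquad D_i^{p-2}(H_{ii})=\beta_i^p\cdot w .
\end{equation}
The first assertion follows because $\beta_i$ and $\beta_l$ commute.

On units, the power operation is given by the infinite loop structure of $\GL_1E$. Explicitly, let $\tau\colon\Sigma^\infty L\to\mathbb S$ be the reduced part of the stable map adjoint to $L\to B\Sigma_p\to\Omega^\infty\mathbb S$. Regard $\phi\in\cO^\times$ as a map from $\mathbb S$ to the function spectrum $(\gl_1E)^{B\bT_+}$. Then $\phi\circ\tau$ is the unit $P(\phi)/\phi^p$ on $B\bT\times L$.

Let $\beta\in\pi_2^s(\CP^\infty)$ be the bottom cell, and let $q\colon L\to S^{2p-2}$ be the collapse onto the top cell. We claim that
\begin{equation}\label{eq:stable}
\beta\circ\Sigma^2\tau=c'\,\beta^p\circ\Sigma^2q
\end{equation}
for some integer $c'$. The finite spectrum $\Sigma^\infty L$ is $p$-power torsion, so we may localize at $p$. Since $\mathcal P^1$, or $\mathrm{Sq}^2$ if $p=2$, is nonzero on $H^2(\CP^\infty;\bF_p)$, the $2p$-cell is attached to the bottom cell by a generator of the $(2p-3)$-stem. The Atiyah--Hirzebruch spectral sequence then shows that $\pi^s_{2p-1}(\CP^\infty)=0$, and that the Hurewicz map identifies $\pi^s_{2p}(\CP^\infty)$ with $p\bZ_{(p)}$. (For $p=2$, the class $\eta^2$ on the bottom cell is killed by $\eta$ on the $4$-cell.) The Pontryagin power $\beta^p$ has Hurewicz image $p!$, so it is a generator. Now $\tau$ is null on the $(2p-4)$-skeleton of $L$, because the positive stems below $2p-3$ vanish. Thus $\beta\circ\Sigma^2\tau$ is null on the $(2p-3)$-skeleton and factors through $\Sigma^2q$. This proves \eqref{eq:stable}.

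Map \eqref{eq:stable} into the $i$th factor of $B\bT$ and let both sides act on $w$. By \eqref{eq:beta} we obtain
\[
P(\phi_i)/\phi_i^p=1+c'\,q^*(\epsilon^{\wedge(p-1)})\,D_i^{p-2}(H_{ii}).
\]
Finally, $q^*(\epsilon^{\wedge(p-1)})$ is a fixed integer multiple of $s^{p-1}$, since $L\to\CP^{p-1}$ has degree prime to $p$ on the top cell.
\end{proof}

\subsection{Restriction to curves}
To restrict this equation to a curve, we use the following version of the formula behind the $p$-linearity of $p$-curvature; compare \cite[\S\S5,7]{Kat}.

\begin{lemma}\label{lem:jacobson}
Let $\partial$ be a derivation of a commutative $\bF_p$-algebra $\Lambda$ and let $\xi_1,\dots,\xi_r\in\Lambda$. Suppose given elements $W_{i_1\dots i_m}\in\Lambda$ for $m\geq1$, symmetric in the indices, with $\partial W_{i_1\dots i_m}=\sum_l\xi_lW_{i_1\dots i_ml}$. Then
\[
\partial^{p-1}\Big(\sum_i\xi_iW_i\Big)=\sum_i\xi_i^p\,W_{i\dots i}+\sum_i\partial^{p-1}(\xi_i)\,W_i,
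\]
where $W_{i\dots i}$ has $p$ indices.
\end{lemma}
\begin{proof}
Extend $\partial$ to $\Lambda[X_1,\dots,X_r]$ by $\partial X_i=0$, and put $\lambda=\sum\xi_iX_i$. The $\Lambda$-linear map $X_{i_1}\cdots X_{i_m}\mapsto W_{i_1\dots i_m}$ on polynomials without constant term intertwines $\partial+\lambda$ with $\partial$. Jacobson's formula states that $(\partial+\lambda)^p=\partial^p+\lambda^p+\partial^{p-1}(\lambda)$ as operators. Evaluating on $1$ gives $(\partial+\lambda)^{p-1}(\lambda)=\lambda^p+\partial^{p-1}(\lambda)$, whose image is the asserted identity.
\end{proof}

We also need the standard congruence $D_i^p\equiv h_1D_i$ modulo $p$. To see it, note that $D_i^p$ is an invariant derivation modulo $p$, hence a scalar multiple of $D_i$. The scalar is the coefficient of $y_1\cdots y_p$ in $y_1+_F\dots+_Fy_p$. It is congruent to $h_1$ because $C_p$ permutes the other monomials of degree $p$ freely.

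Let $\gamma\colon\cO\to E_0[[t]]$ be a continuous $E_0$-algebra map with $\gamma(x_i)\in(t)$, and let $\partial=d/dt$. The chain rule reads
\[
\partial\gamma(f)=\sum_i\xi_i\,\gamma(D_if),\qquad\text{where }\ \xi_i=\partial\gamma(x_i)/\gamma(D_ix_i).
\]

\begin{proposition}\label{prop:curve}
Let $0\leq j<n$, $M\geq1$ and $N=p^{n-j}M$. Suppose that there are $\alpha_{ie}\in E_0[[t]]$ with
\[
\gamma(\phi_i)\equiv1+\sum_{e=0}^{n-1}\alpha_{ie}h_e\pmod{t^N}\qquad\text{for all }i.
\]
Then $\sum_i\xi_i\alpha_{ij}$ lies in the ideal $(\fm,t^M)$.
\end{proposition}
\begin{proof}
We compute in $\Lambda=E_0[[t]]/(p,\fm^2,t^N)$, on which $\partial$ acts because $p$ divides $N$. The ideal $\fm\Lambda$ has square zero and is stable under $\partial$. It is annihilated by $h_1$, since $h_1\in\fm$ if $n\geq2$ and $\fm\Lambda=0$ if $n=1$. Put $z_i=\gamma(\phi_i)-1\in\fm\Lambda$ and $g_e=\sum_i\xi_i\alpha_{ie}$. Then $\gamma(\phi_i)^p=1$ and
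\begin{equation}\label{eq:dz}
\partial z_i=\frac{\partial z_i}{1+z_i}=\sum_l\xi_l\,\gamma(H_{il}).
\end{equation}
We shall evaluate $\Theta=\sum_i\xi_i^p\,\gamma(\theta(\phi_i))\in\Lambda$ in two ways.

First identify $E_0[[t]]$ with $E^0(\CP^\infty)$, so that it also carries the operation $\theta$. Define $\Delta\colon\cO\to\Lambda$ by $\Delta(f)=\gamma(\theta f)-\theta(\gamma f)$. By Lemma~\ref{lem:theta}, $\Delta$ is a derivation, where $f\in\cO$ acts on $\Lambda$ as $\gamma(f)^p$. It vanishes on $E_0$, and the $x_l$ act nilpotently. Hence $\Delta(f)=\sum_l\gamma(D_lf)^p\,\delta_l$ for certain $\delta_l\in\Lambda$. The symmetry of $H$ and \eqref{eq:dz} give
\[
\sum_i\xi_i^p\Delta(\phi_i)=\sum_l\delta_l\Big(\sum_i\xi_i\gamma(H_{il})\Big)^p=\sum_l\delta_l\,(\partial z_l)^p=0 .
\]
So $\Theta=\sum_i\xi_i^p\,\theta(\gamma\phi_i)$. The correction term in the sum formula of Lemma~\ref{lem:theta} vanishes in $\Lambda$ whenever one summand lies in $(\fm,t^N)$. By the product rule, $\theta(\alpha h_e)=\alpha^p\theta(h_e)$ and $\theta(\alpha t^N)=0$ in $\Lambda$ for all $\alpha\in E_0[[t]]$. Thus $\theta(\gamma\phi_i)=\sum_e\alpha_{ie}^p\theta(h_e)$, and $\Theta=\sum_eg_e^p\,\theta(h_e)$.

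For the second evaluation, apply Lemma~\ref{lem:jacobson} with the single element $\xi_i$ and the sequence $\gamma(D_i^mx_i)$, $m\geq1$. Since $\partial^p=0$ on $\Lambda$ and $D_i^p\equiv h_1D_i$, this gives $\partial^{p-1}(\xi_i)=-h_1\xi_i^p$. In particular $\partial^{p-1}(\xi_i)z_i=0$. Next put
\[
W_i=z_i,\qquad W_{i_1\dots i_m}=\gamma(D_{i_3}\cdots D_{i_m}H_{i_1i_2})\quad(m\geq2).
\]
These elements are symmetric in the indices, because $H_{il}=H_{li}$ and $D_{l'}H_{il}=D_lH_{il'}$. They satisfy the hypothesis of Lemma~\ref{lem:jacobson} by \eqref{eq:dz} and the chain rule. That lemma and Proposition~\ref{prop:cartier} give $\Theta=c\,\partial^{p-1}(\sum_i\xi_iz_i)$. Comparing the two evaluations, we find
\begin{equation}\label{eq:key}
\sum_{e=0}^{n-1}g_e^p\,\theta(h_e)=c\sum_{e=0}^{n-1}h_e\,\partial^{p-1}(g_e)\qquad\text{in }\Lambda .
\end{equation}

Put $N_e=N/p^{n-e}$ for $j\leq e\leq n$. We show by descending induction that $g_e\in(\fm,t^{N_e})$ for $j\leq e<n$. Modulo $\fm$, equation \eqref{eq:key} and Lemma~\ref{lem:theta} say that $g_{n-1}^p=0$ in $k[t]/t^N$. This is the case $e=n-1$.

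Let $j\leq e<n-1$, assume the claim for larger indices, and reduce \eqref{eq:key} modulo $(h_0,\dots,h_e,t^{N_{e+1}})$. Since $p$ divides $N_{e+1}$, the ideal $(\fm,t^{N_{e+1}})$ is stable under $\partial$. So the terms of index greater than $e$ vanish on both sides. The other terms on the right vanish, and so do the terms of index less than $e$ on the left, by Lemma~\ref{lem:theta}. What remains is $g_e^p\,h_{e+1}=0$. As $h_{e+1}$ is nonzero in $\fm/(\fm^2,h_0,\dots,h_e)$, we conclude that $g_e^p=0$ in $k[t]/t^{N_{e+1}}$. This completes the induction, and the case $e=j$ is the proposition.
\end{proof}

\section{Topological Hochschild homology of Morava \texorpdfstring{$K$}{K}-theory}\label{sec:morava}
Let $K$ be as in Theorem~\ref{thm:finite}. Choose $u_0=p,u_1,\dots,u_{n-1}$ in $E_0$ with $(u_0,\dots,u_j)=(h_0,\dots,h_j)$ for all $j$. By Theorem~\ref{thm:thom} we can write $K\simeq T(\Omega w)$ for a torus with factors indexed by $0,\dots,n-1$, in such a way that $\phi_i(0)=1+u_i$. By Theorem~\ref{thm:thh}, both $\THH_E(K)$ and $\THH^E(K)$ are even, and
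\[
Z=\pi_0\THH_E(K)=\cO/J .
\]
The elements $\phi_i-1$ and $x_i$ together form a regular system of parameters for $\cO$. So $Z$ is a complete regular local ring of dimension $n$, with maximal ideal $\fn=(x_0,\dots,x_{n-1})$.

Let $\bar k$ be an algebraic closure of $k$, and let $\bar J$ be the ideal generated by $J$ in $\bar k[[x]]=\bar k[[x_0,\dots,x_{n-1}]]$. We define
\[
\mu=\dim_kZ/\fm Z=\dim_{\bar k}\bar k[[x]]/\bar J .
\]

\subsection{Finiteness}
An \emph{arc} is a local $\bar k$-algebra map $\gamma\colon\bar k[[x]]\to\bar k[[t]]$ that is nonzero on some $x_i$. Its \emph{multiplicity} is $\min_i\ord\gamma(x_i)$. We write $\ord_\gamma\bar J$ for the least order of an element of $\gamma(\bar J)$, allowing the value $\infty$.

\begin{lemma}\label{lem:arc}
Let $\gamma$ be an arc of multiplicity $m$.
\begin{enumerate}[(i)]
\item If $\ord\gamma(x_j)=1$ and $\ord\gamma(x_i)>1$ for $i\neq j$, then $\ord_\gamma\bar J<p^{n-j}$.
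\item If $\ord_\gamma\bar J\geq p^nM$, then $t^M$ divides $\partial\gamma(x_i)$ for all $i$.
\item We always have $\ord_\gamma\bar J<p^nm^{n+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
There is a map of commutative ring spectra from $E$ to the Lubin--Tate spectrum over $\bar k$; see \cite{GH} and \cite[\S5]{Ell}. Pushing $w$ forward extends the coefficients of the $\phi_i$, so we may assume $k=\bar k$. Lift $\gamma$ to a map $\cO\to E_0[[t]]$ as in Proposition~\ref{prop:curve}. Each $\xi_i$ is a unit multiple of $\partial\gamma(x_i)$. For $\alpha_{ie}$ as in that proposition we have $u_i=\sum_e\alpha_{ie}(0)h_e$. So the matrix $(\alpha_{ie}(0))$ is triangular modulo $\fm$, with nonzero diagonal entries.

If (i) failed, the proposition with $M=1$ would give $\xi_j(0)\alpha_{jj}(0)\in\fm$, which is impossible. In (ii), we apply the proposition with $N=p^nM$ and each $j$. It shows that the vector $(\xi_i)$ is annihilated by the invertible matrix $(\alpha_{ie})$ modulo $(\fm,t^M)$, and the claim follows.

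For (iii), let $p^e$ be the largest power of $p$ dividing $m$, and put $M=p^{ne}m\leq m^{n+1}$. We prove $\ord_\gamma\bar J<p^nM$ by induction on $e$. Suppose otherwise, so that $t^M$ divides every $\partial\gamma(x_i)$ by (ii). If $e=0$, some $\partial\gamma(x_i)$ has order $m-1<M$, a contradiction. If $e>0$, then $M>m$, and there is an arc $\gamma_1$ of multiplicity $m/p$ such that $\gamma(x_i)(t)\equiv\gamma_1(x_i)(t^p)$ modulo $t^M$. Then $\ord_{\gamma_1}\bar J\geq M/p=p^n\cdot p^{n(e-1)}(m/p)$, contrary to the induction hypothesis.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:finite}]
We construct $f_1,\dots,f_n\in\bar J$ inductively so that the numbers
\[
\ell_d=\dim_{\bar k}\bar k[[x]]/(f_1,\dots,f_d,x_d,\dots,x_{n-1})
\]
are finite and satisfy $\ell_{d+1}<p^n\ell_d^{\,n+1}$. Here $\ell_0=1$. Given $f_1,\dots,f_d$ with $d<n$, the ring
\[
B=\bar k[[x]]/(f_1,\dots,f_d,x_{d+1},\dots,x_{n-1})
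\]
is a one-dimensional complete intersection. For each minimal prime $\fq$, the normalization of $B/\fq$ is isomorphic to $\bar k[[t]]$ and defines an arc $\gamma_\fq$. If $f$ lies in no minimal prime, then
\[
\dim_{\bar k}B/f=\sum_\fq\operatorname{length}(B_\fq)\,\ord\gamma_\fq(f)
\]
by \cite[Appendix~A]{Ful}. For $f=x_d$ this sum is $\ell_d$. Since $\bar k$ is infinite, some linear combination $f_{d+1}$ of the generators of $\bar J$ has order $\ord_{\gamma_\fq}\bar J$ on every $\gamma_\fq$. By Lemma~\ref{lem:arc}(iii), this order is less than $p^n(\ord\gamma_\fq(x_d))^{n+1}$. Summing over $\fq$ gives $\ell_{d+1}<p^n\ell_d^{\,n+1}$. Equivalently $p\ell_{d+1}<(p\ell_d)^{n+1}$, and so $\mu\leq\ell_n<p^{(n+1)^n-1}$.

By completeness $Z$ is a finite $E_0$-module. It has depth $n$, so it is free by the Auslander--Buchsbaum formula, and its rank is $\mu$. The $\cO$-module $E_0(B\bT)$ is the local cohomology module $H^n_{(x)}(\cO)=\cO/(x_0^\infty,\dots,x_{n-1}^\infty)$. Since $\fm Z$ has radical $\fn$, Theorem~\ref{thm:thh} gives
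\[
\pi_0\THH^E(K)\cong H^n_{\fn}(Z)=H^n_\fm(Z)\cong(E_0/\fm^\infty)^{\oplus\mu}.\qedhere
\]
\end{proof}

\subsection{The calculation for \texorpdfstring{$K(n)$}{K(n)}}
From now on $E=E_n$ and $k=\bF_{p^n}$, so that $E_*=W(k)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ with $|u|=2$. The commutative ring spectrum $\hE$ is the homotopy fixed point spectrum of $E$ for the group $k^\times\rtimes\mathrm{Gal}(k/\bF_p)$; see \cite[\S5.4]{Rog}. We have $v_j=u_ju^{p^j-1}$ for $j<n$ and $v_n=u^{p^n-1}$, and $E$ is a finite free $\hE$-module.

An element of a $W(k)$-linear representation of $k^\times$ has \emph{weight} $e\in\bZ/(p^n-1)$ if it transforms like $u^e$. Thus $u_j$ has weight $1-p^j$. Since $k^\times$ has order prime to $p$, every such representation is the sum of its weight spaces.

Fix an $\hE$-algebra structure on $K(n)$ and let $K=E\wedge_{\hE}K(n)$. The spectra $\THH_E(K)$ and $\THH^E(K)$ are obtained from those in Theorem~\ref{thm:Kn} by applying $E\wedge_{\hE}-$. In particular $k^\times$ acts on them. The map $w$ need not be equivariant, but the coordinates it provides are homogeneous to first order.

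\begin{lemma}\label{lem:weight}
The class of $x_j$ in $\fn/\fn^2$ has weight $p^j$.
\end{lemma}
\begin{proof}
Let $A\to K$ be an algebra map, where $A_*=E_*/IE_*$ for an ideal $I\subset E_0$, and let $\bar A$ be the cofiber of $E\to A$. Then $\pi_1\bar A=I$. The Tot tower of $\THH_E(A;K)$ has layers $\Sigma^{-m}\Hom_E(\bar A^{\wedge_E m},K)$ for $m\geq0$. The layer $m=1$ gives a map
\[
\sigma_A\colon\ker\big(\pi_0\THH_E(A;K)\to K_0\big)\to\Hom_{E_0}(I,\pi_2K)
\]
which is natural in $A$. It is $Z$-linear, since $Z$ acts by endomorphisms of the bimodule $K$. For $A=K$ we thus obtain a map
\[
\sigma\colon\fn/\fn^2\to\Hom_k(\fm/\fm^2,\pi_2K).
\]
This map is $k^\times$-equivariant, because the tower is obtained by base change from $\hE$.

Now take $A=A_j$ as in Remark~\ref{rem:circle}, so that $I=(u_j)$ and $\bar A_j\simeq\Sigma E$. All layers are even, so $\sigma_{A_j}$ is surjective. By that remark, its source is generated over $Z$ by the image of $x_j$, and $x_l$ maps to zero for $l\neq j$. By naturality, $\sigma(x_l)(u_j)$ is nonzero exactly when $l=j$. So $\sigma$ is an isomorphism, and $\sigma(x_j)$ has weight $1-(1-p^j)=p^j$.
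\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Kn}]
Choose $q_j\in Z$ of weight $p^j$ with $q_j\equiv x_j$ modulo $\fn^2$. We get an equivariant surjection $W(k)[[y_0,\dots,y_{n-1}]]\to Z$ sending $y_j$ to $q_j$. Since $u_j\in\fn$, it is the image of a series $f_j$ of weight $1-p^j$ without constant term. The kernel of the surjection is generated by $p-f_0$, because the quotient by this element is already a regular local ring of dimension $n$. Hence
\[
Z/\fm Z\cong k[[y_0,\dots,y_{n-1}]]/(f_0,\dots,f_{n-1}).
\]
Give $y_j$ the integer degree $p^j$. A monomial in $f_j$ has positive degree congruent to $1-p^j$ modulo $p^n-1$. Its degree is therefore either $p^n-p^j$ or at least $2p^n-p^j-1\geq p^n$. Let $f_j^\circ\in k[y]$ be the reduction of the part of degree $p^n-p^j$.

Suppose that the $f_l^\circ$ have a common zero $(c_0,\dots,c_{n-1})\neq0$ over $\bar k$, and let $j$ be minimal with $c_j\neq0$. Substitute $y_l=0$ for $l<j$ and $y_l=c_lt^{p^{l-j}}$ for $l\geq j$. This annihilates the $f_l^\circ$, and it sends monomials of degree at least $p^n$ into $(t^{p^{n-j}})$. It thus defines a homomorphism $\bar k[[x]]/\bar J\to\bar k[t]/t^{p^{n-j}}$, which we lift to an arc $\gamma$. Modulo $t^2$ we have $\gamma(x_j)=c_jt$ and $\gamma(x_l)=0$ for $l\neq j$. This contradicts Lemma~\ref{lem:arc}(i).

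So the $f_j^\circ$ form a regular sequence, and consequently they generate the ideal of initial forms of $(f_0,\dots,f_{n-1})$. The associated graded of $Z/\fm Z$ therefore has Hilbert series
\[
\prod_{j=0}^{n-1}\frac{1-t^{p^n-p^j}}{1-t^{p^j}}=\sum_{a\in\mathcal A}t^{\|a\|}.
\]
Thus $\mu=\prod_{i=1}^n(p^i-1)$, and $Z/\fm Z$ has a basis with weights $\|a\|$, $a\in\mathcal A$.

For a graded $K(n)_*$-module $V$, the weight $e$ part of $(E_*\otimes_{\hE_*}V)_0$ is $k\otimes_{\bF_p}V_{-2e}$. So $\pi_*\THH_{\hE}(K(n))/I_n$ has a basis in degrees $-2\|a\|$. Lifts of its elements give a basis of the free module $\pi_*\THH_E(K)$ after extension of scalars to $E_*$. By faithful flatness they form a basis over $\hE_*$, which is the first isomorphism.

For the second isomorphism we use the following result of Angeltveit \cite[\S1]{Ang}. The spectral sequences for $\THH_E(K)$ and $\THH^E(K)$ collapse. Their $E_2$-terms are a polynomial ring on $n$ generators over $K_*$ and its dual module of divided powers, compatibly with the action of cohomology on homology. It follows that the $Z$-socle of $\pi_0\THH^E(K)$ is the image of $K_0$, a line of weight zero.

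Let $U\subset\pi_0\THH^E(K)$ be the annihilator of $\fm$. It has dimension $\mu$ by the first assertion of Theorem~\ref{thm:finite}. An equivariant functional $U\to k$ that is nonzero on the socle induces an equivariant injection $U\to\Hom_k(Z/\fm Z,k)$. This is an isomorphism for dimension reasons, so $U$ has weights $-\|a\|$. Hence the $\hE_*$-socle of $\pi_*\THH^{\hE}(K(n))$ is $\bigoplus_a\Sigma^{2\|a\|}K(n)_*$.

Finally, $\pi_*\THH^{\hE}(K(n))$ is an $\hE_*$-module summand of $(E_*/\fm^\infty)^{\oplus\mu}$. The latter is a finite sum of shifts of $\hE_*/I_n^\infty$. So the summand is graded injective and $I_n$-power torsion, and it is therefore the injective hull of its socle. The injective hull of $K(n)_*$ is $\Sigma^\delta\hE_*/I_n^\infty$, which gives the result.
\end{proof}

\subsection{Realization of ranks}
It remains to construct the algebra structures listed in Theorem~\ref{thm:finite}.

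\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:finite}]
For $0\leq j<n$, give $\hE/v_j$ an $\hE$-algebra structure \cite[\S3]{Ang}, where $v_0=p$. By Theorem~\ref{thm:thom}(ii), its base change to $E$ is $T(\Omega w_j)$ for a map $w_j\colon\CP^\infty\to B^2\GL_1E$ representing $1+u_j$ on $S^2$. Let $w$ be the external sum of the $w_j$. Then $\phi_j$ involves only $x_j$, and $\mu$ is the product of the orders of the series $\phi_j-1\in k[[x_j]]$. The $j$th order is at most $p^{n-j}-1$, by Lemma~\ref{lem:arc}(i) applied to the $j$th axis. The algebra $T(\Omega w)$ is the smash product of the $T(\Omega w_j)$, so it is a base change from $\hE$. By Theorem~\ref{thm:Kn}, all of these inequalities are equalities.

Now let $1\leq m<p^{n-j}-1$ with $p\nmid m+1$. By evenness there is a map $w'\colon\CP^\infty/\CP^m\to B^2\GL_1E$ that represents an $E_0$-module generator of $\pi_{2m}(E)$ on the bottom cell. The multiplication $S^2\times\CP^m\to\CP^{m+1}$ has degree $m+1$. So $\beta\cdot w'\equiv1+(m+1)\nu x^m$ modulo $x^{m+1}$ for a unit $\nu$. Replacing $w_j$ by $w_j+w'$ multiplies $\phi_j$ by this series. This preserves $\phi_j(0)$ and changes the $j$th order to $m$. The factors can be modified independently, and all the stated products result.
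\end{proof}

\end{document}
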